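\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ini}{{\rm in}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Hartree-Fock dynamics of infinite Coulomb systems]
{Global-in-time solutions to the Hartree-Fock equation for infinite Coulomb systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the time-dependent Hartree-Fock equation for infinitely many electrons in $\R^3$, with the unscreened Coulomb potential in both the direct and the exchange term, and with no cut-off. We prove global well-posedness for arbitrarily large perturbations of an extended stationary state. This state may be the electron gas at zero or positive temperature, or a metallic or insulating crystal with point nuclei, and it need not be stable. Following Hainzl, Lewin and Sparber, we measure the energy relative to an infinite reference state. Here this energy need not be bounded below. We show that Pauli's principle makes it coercive up to terms which grow at most exponentially, provided the reference state is accelerated by the long-wave part of the electric field. The result extends to infinitely many moving smeared nuclei.
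\end{abstract}

\maketitle

\section{Introduction}

In the Hartree-Fock approximation, a system of electrons is described by its \emph{one-body density matrix}. This is an operator $\gamma$ on $L^2(\R^3,\mathbb C^2)$ which obeys Pauli's principle $0\le\gamma\le1$. Its evolution equation goes back to Dirac \cite{D}. For finitely many particles, conservation of energy leads to global solutions \cite{BDF,Ch}. In a piece of bulk matter, however, the density $\rho_\gamma(x)=\tr_{\mathbb C^2}\gamma(x,x)$ does not decay at infinity, and both the particle number and the energy are infinite.

This paper deals with such extended systems. We fix a stationary state $\gamma_*$ of density $\rho_*$, and we call $U$ the total electrostatic potential of its nuclei and electrons. After a local perturbation, the electrons evolve according to
\begin{equation}\label{HF}
i\frac{d}{dt}\gamma=\Big[-\Delta+U+\alpha(\rho_\gamma-\rho_*-\nu)*\frac1{|\cdot|}-\lambda\frac{\gamma(x,y)}{|x-y|}\,,\,\gamma\Big].
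\end{equation}
Here $\nu(t)$ is an additional external charge density and $\alpha>0$. The term containing $\lambda$ is the \emph{exchange term}. The Hartree-Fock model has $\lambda=\alpha$, and the reduced model has $\lambda=0$.

A way of handling infinitely many fermions was found by Hainzl, Lewin and Sparber \cite{HLS}, for the Dirac sea with an ultraviolet cut-off. They subtract the energy of the reference state. The remainder is conserved, and the constraint on $\gamma$ makes it coercive, so that local solutions are global. The same scheme was used by Canc\`es and Stoltz \cite{CS} for insulating crystals without exchange, and by Borrelli and Morellini \cite{BM} for graphene with a cut-off. Lewin and Sabin \cite{LS} carried it over to homogeneous gases, for short-range potentials and without exchange; see \cite{CHP} for contact interactions.

With exchange at positive density, the global results we know of concern small perturbations of homogeneous states, with short-range potentials and a weak exchange term. They are due to Collot, Danesi, de Suzzoni and Mal\'ez\'e \cite{CDSM} and to Nguyen and You \cite{NY2}, and they give asymptotic stability. The linearized reduced equation with Coulomb interaction is studied in \cite{NY1}. To our knowledge, the Cauchy problem for \eqref{HF} with $\lambda=\alpha$ has remained open, even for the Fermi sea $\gamma_F=1(|p|\le k_F)$, $p=-i\nabla$, of the electron gas.

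There are two obstacles. First, the exchange term prevents $\gamma_F$ from being a ground state, at any density \cite{Ov,GHL}. One therefore cannot expect the relative energy to be bounded below, and the same is true of any unstable $\gamma_*$. Second, there is an infrared problem. The Hilbert-Schmidt norm of the source term $[V,\gamma_F]$ satisfies
\begin{equation}\label{IR}
\|[V,\gamma_F]\|_2^2\asymp\int_{\R^3}\min(|k|,1)\,|\widehat V(k)|^2\,dk .
\end{equation}
This is not controlled by the electrostatic energy $\int|\nabla V|^2$, and it is infinite for the potential of a net charge.

We deal with both by comparing $\gamma(t)$ with a \emph{moving} reference state. We write
$$\gamma=\Phi\Phi^*,\qquad \Phi=e^{-i\theta}\gamma_*^{1/2}+Z,$$
where $\theta$ is the time integral of the low-frequency part of the potential. The phase removes the divergence \eqref{IR} and commutes with the formation of the exchange term. The relative energy then controls $\nabla Z$ and the electric field, up to a lower-order quantity. Pauli's principle, in the form $\|\Phi\|\le1$, shows that this quantity obeys a \emph{linear} differential inequality. No gap, periodicity, stability or smallness is needed.

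The factorization of $\gamma$ is an operator version of de Suzzoni's random field formulation \cite{dS}, in which modified energies around an equilibrium were already used for contact interactions without exchange. A static bound on the exchange energy by the kinetic energy and the number of excitations appears in \cite{GHL}. Our phase is a partial change to the temporal gauge, and it resembles the description of the Gross-Pitaevskii energy space in \cite{Ge}.

Section \ref{s2} contains the setting and the two theorems. They are proved in Section \ref{s3}.

\section{Definitions and main results}\label{s2}

We write $\|B\|$, $\|B\|_1$ and $\|B\|_2$ for the operator, trace and Hilbert-Schmidt norms. Let $\Omega_z$, $z\in\mathbb Z^3$, be the unit cubes and $\chi_z$ their characteristic functions. A function $g$ belongs to $L^2_{\rm ul}$ if $\sup_z\|\chi_zg\|_{L^2}<\infty$. If all the $\chi_zB$ are Hilbert-Schmidt, we view the row $B(x):=B(x,\cdot)$ of the kernel as a vector in $L^2(\R^3,\mathbb C^{2\times2})$, with norm $|B(x)|$. Thus
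$$\|gB\|_2^2=\int|g(x)|^2|B(x)|^2\,dx,\qquad \rho_{BB^*}(x)=|B(x)|^2 .$$

Let $X_G$ be the operator with kernel $\lambda G(x,y)/|x-y|$. We split $|x|^{-1}=w_1+w_2$, where $w_1=\eta/|x|$ and $0\le\eta\in C_c^\infty$ equals $1$ near the origin. Since $\widehat{w}_2\in L^1$, the part of $X_G$ coming from $w_2$ is an average of the operators $e^{ik\cdot x}Ge^{-ik\cdot x}$, and its norm is at most $C\|G\|$. If $0\le\gamma\le1$, then $|\gamma(x,y)|^2\le\rho_\gamma(x)\rho_\gamma(y)$, so the part of $X_\gamma$ coming from $w_1$ has norm at most $|\lambda|\,\|w_1*\rho_\gamma\|_{L^\infty}$. Hence $X_\gamma$ is bounded when $\rho_\gamma\in L^2_{\rm ul}$.

Our assumption on the reference state is the following.

\smallskip
\noindent\textbf{(H)} \emph{The potential $U\in L^2_{\rm ul}$ is real, $0\le\gamma_*\le1$ and $\rho_*\in L^2_{\rm ul}$. The operator $\gamma_*$ commutes with
$$H_*:=-\Delta+U-X_{\gamma_*},$$
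and $H_*^3\gamma_*^{1/2}$ is bounded.}
\smallskip

Potentials in $L^2_{\rm ul}(\R^3)$ are infinitesimally $\Delta$-bounded \cite[Theorem XIII.96]{RS}. So $H_*$ is self-adjoint on $H^2$, with form domain $H^1$. Adding a constant to $U$, we assume $H_*\ge1$.

\begin{remark}
Assumption (H) holds in the following cases.

(i) \emph{The electron gas.} Here $U$ is constant and $\gamma_*=f(p)$, for any measurable $f$ with $0\le f\le\min(1,C|p|^{-12})$. This includes the Fermi sea, the thermal states, and non-monotone distributions.

(ii) \emph{Crystals with point nuclei.} Periodic Hartree-Fock minimizers exist \cite{CLL}. They are projectors which commute with $H_*$ and satisfy $\gamma_*\le1(H_*\le\mu)$ for some $\mu\in\R$ \cite{GL}. It does not matter whether $\mu$ lies in a gap.
\end{remark}

Next we introduce the function spaces. Let $\cY$ be the Hilbert space of operators with kernel in $H^1(\R^6)$, normed by
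$$\|Z\|_\cY^2=\|H_*^{1/2}Z\|_2^2+\|ZH_*^{1/2}\|_2^2 .$$
The following spaces consist of real functions. We call $\cC=\dot H^{-1}(\R^3)$ the Coulomb space, and we put $\cV=\dot H^1\cap\dot H^2$, where $\dot H^1\subset L^6$. With $\Pi=1(|p|\le1)$, we set $\Theta=\Pi\dot H^1$, normed by $\|\nabla\theta\|_{L^2}$. For $\theta\in\Theta$ we write
\begin{gather*}
A=\nabla\theta,\qquad \Phi_*=\gamma_*^{1/2},\qquad \Phi_\theta=e^{-i\theta}\Phi_*,\qquad\gamma_\theta=\Phi_\theta\Phi_\theta^*,\\
H_\theta=-\Delta+U-X_{\gamma_\theta}.
\end{gather*}
Since $X_{\gamma_\theta}=e^{-i\theta}X_{\gamma_*}e^{i\theta}$ and $[H_*,\Phi_*]=0$, we have
\begin{equation}\label{G}
G_\theta:=H_\theta\Phi_\theta-\Phi_\theta H_*=e^{-i\theta}\big(2iA\cdot\nabla+i\dv A+|A|^2\big)\Phi_* .
\end{equation}

An initial state $\gamma_\ini=\Phi_\ini\Phi_\ini^*$ is called \emph{admissible} if
$$\Phi_\ini=\Phi_{\theta_\ini}+Z_\ini,\quad \theta_\ini\in\Theta,\quad Z_\ini\in\cY,\quad\|\Phi_\ini\|\le1,\quad\rho_{\gamma_\ini}-\rho_*\in\cC .$$

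\begin{remark}
Suppose that $\gamma_*=P$ is a projector. Then every $0\le\gamma\le1$ with $\rho_\gamma-\rho_*\in\cC$ and
$$\tr H_*^{1/2}\big(P^\perp\gamma P^\perp+P(1-\gamma)P\big)H_*^{1/2}<\infty$$
is admissible. Indeed $Z=\gamma^{1/2}-P$ is self-adjoint, $P^\perp Z^2P^\perp=P^\perp\gamma P^\perp$, and $PZ^2P\le P(1-\gamma)P$. If $\gamma$ is itself a projector, the trace condition reads $\gamma-P\in\cY$. This is the analogue of the class of data in \cite{HLS}.
\end{remark}

A \emph{solution} of \eqref{HF} on an interval $I\ni0$ is a pair $(\gamma,V)$ such that
\begin{itemize}
\item[(a)] $V\in C(I,\cV)$ and $-\Delta V=4\pi\alpha(\rho_\gamma-\rho_*-\nu)$;
\item[(b)] $Q:=\gamma-\gamma_\theta\in C(I,\cY)$, where $\theta(t)=\theta_\ini+\int_0^t\Pi V(s)\,ds$;
\item[(c)] $\gamma(t)=\cU(t)\gamma_\ini\,\cU(t)^*$, where $\cU$ is the unitary propagator of $-\Delta+U+V-X_\gamma$, with $\cU(0)=1$.
\end{itemize}
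By Lemma \ref{exch} below, the Hamiltonian in (c) is a bounded and norm-continuous perturbation of $H_*$, so $\cU$ is given by a Dyson series. Condition (b) says that $\gamma(t)-e^{-i\int_0^t\Pi V}\gamma_\ini e^{i\int_0^t\Pi V}$ is continuous in $\cY$. It therefore does not depend on how $\gamma_\ini$ is represented.

For $\Phi=\Phi_\theta+Z$ and $Q=\Phi\Phi^*-\gamma_\theta$, we define the \emph{relative energy}
\begin{multline}\label{E}
\cE=\tr(Z^*H_\theta Z)-\tr(ZH_*Z^*)+2\re\tr(Z^*G_\theta)+\int\rho_*|A|^2\\
-\frac12\tr(QX_Q)+\frac1{8\pi\alpha}\int|\nabla V|^2 ,
\end{multline}
where the first two traces are understood as quadratic forms. Formally, $\cE$ is the Hartree-Fock energy of $\Phi\Phi^*$ minus the constant of motion $\tr(\Phi H_*\Phi^*)$, counted from its infinite value at $\Phi_*$.

Our main result is the following.

\begin{theorem}\label{T1}
Let $\alpha>0$, $\lambda\in\R$ and $\nu\in C^1(\R,\cC)\cap C(\R,L^2)$, and assume {\rm(H)}. For every admissible $\gamma_\ini$, equation \eqref{HF} has a unique solution, and this solution exists for all $t\in\R$. It has the form $\gamma=(\Phi_\theta+Z)(\Phi_\theta+Z)^*$ with $Z\in C(\R,\cY)$ and $Z(0)=Z_\ini$, and
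\begin{equation}\label{bal}
\cE(t)=\cE(0)-\int_0^t\!\int_{\R^3}V\,\partial_s\nu\,dx\,ds .
\end{equation}
Moreover, $\mathcal M:=\|Z\|_\cY^2+\|\nabla\theta\|_{L^2}^2+\|\nabla V\|_{L^2}^2$ satisfies
\begin{equation}\label{exp}
\mathcal M(t)\le Ce^{C|t|}\Big(\mathcal M(0)+\Big|\int_0^t\|\partial_s\nu\|_\cC^2\,ds\Big|\Big),
\end{equation}
where $C$ depends only on $\alpha$, $\lambda$, $U$ and $\gamma_*$. On bounded time intervals, $(Z,\theta,\Pi V)\in\cY\times\Theta\times\Theta$ is a locally Lipschitz function of its initial value.
\end{theorem}

The rate in \eqref{exp} does not depend on the size of the data. We make no claim about the behavior as $t\to\infty$. Note also that the nuclei of the reference system may be points, whereas the additional charge $\nu$ has to be smeared.

\begin{remark}
If $\gamma_*$ and $\gamma_\ini$ are projectors, then $Q(t)$ is a difference of projectors. The relative charge $\tr Q(t)^3$ is then an integer \cite{ASS}, and it is constant by continuity, as in \cite{HLS}. If $\gamma_*=f(p)$ with $\nabla f\in L^2$, then $\|\gamma_\theta-\gamma_*\|_2\le C\|\nabla f\|_{L^2}\|A\|_{L^2}$, so $\gamma(t)-\gamma_*$ is itself Hilbert-Schmidt.
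\end{remark}

The nuclei may also be allowed to move. Let $(R_j)$ be a countable family of points with a bounded number in each $\Omega_z$. Let $m\in C_c^\infty(\R^3)$ be the real charge profile of a nucleus and $M>0$ its mass. We write $g_m(y)=\int m(x-y)g(x)\,dx$. The displacements $\xi_j$ are coupled to \eqref{HF} through
\begin{equation}\label{Newton}
\begin{gathered}
M\ddot\xi_j=\nabla(U+V)_m(R_j+\xi_j),\\
\nu=\sum_j\big(m(\cdot-R_j-\xi_j)-m(\cdot-R_j)\big).
\end{gathered}
\end{equation}

\begin{theorem}\label{T2}
Let $\alpha>0$ and $\lambda\in\R$. Assume {\rm(H)} and the equilibrium condition $\nabla U_m(R_j)=0$ for all $j$. For every admissible $\gamma_\ini$ and all $\xi(0),\dot\xi(0)\in\ell^2$, the system \eqref{HF}, \eqref{Newton} has a unique solution with $\xi\in C^2(\R,\ell^2)$. The quantity $\mathcal M+\|\xi\|_{\ell^2}^2+\|\dot\xi\|_{\ell^2}^2$ is at most $Ce^{C|t|}$ times its initial value.
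\end{theorem}

For molecules, a system of this type was solved by Canc\`es and Le Bris \cite{CL}. For infinite crystals, a linearized Schr\"odinger-Poisson-Newton model is studied in \cite{KK}.

Our proof follows the order of \cite{HLS}: local existence, propagation of the constraints, conservation of energy, and an a priori bound. The Coulomb norm of $\rho_\gamma-\rho_*$ is not controlled by $\|Z\|_\cY$. We therefore treat $\varphi=\Pi V$ as an independent unknown, driven by the current. Given $(Z,\theta,\varphi)\in\cY\times\Theta\times\Theta$, we put
\begin{align*}
Q&=Z\Phi_\theta^*+\Phi_\theta Z^*+ZZ^*,\qquad\gamma=\gamma_\theta+Q,\\
\rho_Q&=2\re\langle\Phi_\theta(x),Z(x)\rangle+|Z(x)|^2,\\
J&=-2\rho_*A+2\im\big(\langle Z(x),\nabla\Phi_\theta(x)\rangle+\langle\Phi_\theta(x)+Z(x),\nabla Z(x)\rangle\big),\\
V_h&=4\pi\alpha(-\Delta)^{-1}(1-\Pi)(\rho_Q-\nu),\qquad V=\varphi+V_h,
\end{align*}
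and
\begin{equation}\label{WG}
W=V-X_\gamma+X_{\gamma_*},\qquad\Gamma=G_\theta+(V_h-X_Q)\Phi_\theta .
\end{equation}
The system that we actually solve is
\begin{equation}\label{sys}
\left\{\begin{aligned}
i\dot Z&=[H_*,Z]+WZ+\Gamma,\\
\dot\theta&=\varphi,\\
\dot\varphi&=-4\pi\alpha(-\Delta)^{-1}\Pi(\dv J+\dot\nu),
\end{aligned}\right.
\end{equation}
with initial values $Z_\ini$, $\theta_\ini$ and $\varphi_\ini=4\pi\alpha(-\Delta)^{-1}\Pi(\rho_{\gamma_\ini}-\rho_*-\nu(0))$.

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{s3}

Constants denoted by $C$ or $c$ depend only on $\alpha,\lambda,U,\gamma_*$. Hardy's inequality gives $|(X_Gu)(x)|\le C|G(x)|\,\|\nabla u\|_{L^2}$. From this bound, and from Hardy's inequality in the first variable of $G$, we get
\begin{equation}\label{Hardy}
|(X_GB)(x)|\le C|G(x)|\,\|\nabla B\|,\qquad\|X_G\|_2\le C\|\nabla G\|_2 .
\end{equation}

We first collect what is needed about the reference state.

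\begin{lemma}\label{ref}
Let $B=\Phi_*H_*^s$ with $0\le s\le1$. Then $(1-\Delta)B$ is bounded and $\sup_x|B(x)|\le C$. Moreover $\sup_z\|\chi_z\partial^aB\|_2\le C$ for $|a|\le2$, and
\begin{equation}\label{gB}
\|gB\|_2\le C\|g\|_{L^2},\quad\|g\,\partial^aB\|_2\le C\|g\|_{H^2},\quad\||g|^2B\|_1\le C\|g\|_{H^2}^2 .
\end{equation}
\end{lemma}

\begin{proof}
By (H), both $B$ and $H_*B$ map $L^2$ boundedly into $H^2\subset L^\infty$. Their rows are therefore uniformly bounded. In particular $|\gamma_*(x)|\le C$, and by \eqref{Hardy} the rows of $X_{\gamma_*}B$ are uniformly bounded too. The identity
$$-\Delta B=H_*B-UB+X_{\gamma_*}B$$
then gives $\sup_z\|\chi_z\Delta B\|_2\le C$.

Let $(e_j)$ be an orthonormal basis, and let $\Omega_z'$ be the union of $\Omega_z$ and its neighbors. We apply the interior elliptic estimate
$$\|u\|_{H^2(\Omega_z)}^2\le C\|\Delta u\|_{L^2(\Omega_z')}^2+C\|u\|_{L^2(\Omega_z')}^2$$
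to $u=Be_j$ and sum over $j$. This shows that $B$ is Hilbert-Schmidt from $L^2(\R^3)$ into $H^2(\Omega_z)$, uniformly in $z$. The embedding $H^2(\Omega_z)\subset L^2(\Omega_z)$ is also Hilbert-Schmidt, because its singular values are $O(j^{-2/3})$. Hence $\sup_z\|\chi_zB\|_1\le C$. Now \eqref{gB} follows from the Sobolev inequality
\begin{equation}\label{Sob}
\sum_z\sup_{\Omega_z}|g|^2\le C\|g\|_{H^2}^2 .\qedhere
\end{equation}
\end{proof}

For $\theta\in\Theta$, the norms $\|\theta\|_{L^\infty}$ and $\|A\|_{H^k}$ are bounded by $C_k\|A\|_{L^2}$. In particular $\theta\mapsto e^{\pm i\theta}$ is Lipschitz on bounded sets of $\Theta$, with values in the bounded operators on $L^2$, $H^1$ and $H^2$.

\begin{lemma}\label{exch}
The operator $X_{\gamma_*}$ is bounded on $H^1$. For $Q\in\cY$, the operator $X_Q$ is bounded on $L^2$ and on $H^1$, with norm at most $C\|Q\|_\cY$, and
$$\|X_QB\|_\cY\le C\|Q\|_\cY\big(\|\nabla B\|+\|BH_*^{1/2}\|\big).$$
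\end{lemma}

\begin{proof}
Translation invariance of the Coulomb potential gives $\nabla X_G=X_G\nabla+X_{[\nabla,G]}$. Together with \eqref{Hardy}, this proves the statements about $X_Q$.

Now take $G=[\partial_k,\gamma_*]$. By Lemma \ref{ref}, $G$ is bounded and $\sup_z\|\chi_zG\|_2\le C$. The $w_2$ part of $X_G$ is thus bounded on $L^2$. For the $w_1$ part, Hardy's inequality bounds the value at $x$ by $C|G(x)|\,\|u\|_{H^1(B(x,r))}$, where $r$ depends only on $\eta$. Squaring and integrating cube by cube shows that $X_G$ maps $H^1$ boundedly into $L^2$.
\end{proof}

We turn to local solutions. The group $Z\mapsto e^{-itH_*}Ze^{itH_*}$ is unitary and strongly continuous on $\cY$, and we understand \eqref{sys} in the corresponding integral form.

\begin{lemma}\label{local}
For any initial value in $\cY\times\Theta\times\Theta$, the system \eqref{sys} has a unique maximal continuous solution. It can stop at a finite time only if its norm becomes unbounded. On compact subintervals it depends on the initial value in a locally Lipschitz way.
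\end{lemma}

\begin{proof}
By the standard theory of semilinear equations \cite[Section 6.1]{Pa}, it suffices to show that the terms other than $[H_*,Z]$ are continuous in $t$ and Lipschitz on bounded sets, locally uniformly in $t$. Each term is a sum of multilinear expressions in $Z$, $A$, $\varphi$, $\nu$, $\dot\nu$ and $e^{\pm i\theta}$. So it is enough to bound these expressions.

Since $\nabla\Phi_\theta$ is bounded, $Q\in\cY$. The function $|Z(x)|$ is bounded in $L^2\cap L^6$ by $C\|Z\|_\cY$, and $|\Phi_\theta(x)|\le C$. Hence $\rho_Q\in L^2$, $V_h\in H^2$ and $V\in\cV$. Elements of $\cV$ are bounded and have their gradient in $L^3$, so they are multipliers on $L^2$ and $H^1$. By Lemma \ref{exch},
$$W=V-e^{-i\theta}X_{\gamma_*}e^{i\theta}+X_{\gamma_*}-X_Q$$
is bounded on $L^2$ and $H^1$. Therefore $WZ\in\cY$.

We have $G_\theta\in\cY$ and $V_h\Phi_\theta\in\cY$ by \eqref{G} and \eqref{gB}. Here we use $s=\frac12$ for the weight on the right, and $s=0$ with $|a|\le2$ for the derivative on the left. Lemma \ref{exch} gives $X_Q\Phi_\theta\in\cY$. Thus $\Gamma\in\cY$.

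Finally, $\|\chi_z\Phi_\theta\|_2$ and $\|\chi_z\nabla\Phi_\theta\|_2$ are bounded uniformly in $z$. The Cauchy-Schwarz inequality on each cube then gives
$$\sum_z\|J\|_{L^1(\Omega_z)}^2<\infty .$$
By duality and \eqref{Sob}, this sum controls $\|\Pi J\|_{L^2}^2$. Hence $(-\Delta)^{-1}\Pi\dv J\in\Theta$.
\end{proof}

The next lemma shows that Pauli's principle and Poisson's equation are propagated.

\begin{lemma}\label{equiv}
For admissible data, a solution of \eqref{sys} defines a solution $(\gamma,V)$ of \eqref{HF}, and every solution of \eqref{HF} arises in this way. Moreover $\Phi=\Phi_\theta+Z$ satisfies $\|\Phi(t)\|\le1$.
\end{lemma}

\begin{proof}
Start from a solution of either problem. In both cases $V\in C(I,\cV)$, $Q\in C(I,\cY)$ and $\dot\theta=\Pi V$. Define $W$ and $\Gamma$ by \eqref{WG}, with $V_h=(1-\Pi)V$. As in the previous proof, $\Gamma\in C(I,\cY)$, and $W$ is self-adjoint and norm-continuous on $L^2$ and $H^1$. Let $\cU$ be the propagator of $H_*+W=-\Delta+U+V-X_\gamma$. It preserves $H^1$.

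By \eqref{G},
$$i\partial_t\Phi_\theta=(\Pi V)\Phi_\theta=[H_*,\Phi_\theta]+W\Phi_\theta-\Gamma .$$
Put
\begin{equation}\label{Phi}
\Phi(t):=\cU(t)\Phi_\ini e^{itH_*}.
\end{equation}
Then $\Phi-\Phi_\theta$ solves the \emph{linear} equation $i\dot Z=[H_*,Z]+WZ+\Gamma$ with initial value $Z_\ini$. This equation has a unique strongly continuous solution in the bounded operators, and that solution lies in $C(I,\cY)$.

If we started from \eqref{sys}, it follows that $\Phi=\Phi_\theta+Z$. This gives (c) and $\|\Phi\|\le1$. If we started from \eqref{HF}, we define $Z=\Phi-\Phi_\theta$. Then $\gamma=\Phi\Phi^*$ by (c), and the first two equations of \eqref{sys} hold. In both cases it remains to show that the third equation of \eqref{sys} is equivalent to $-\Delta\Pi V=4\pi\alpha\Pi(\rho_Q-\nu)$. The latter holds at $t=0$, so the equivalence follows from the continuity equation
\begin{equation}\label{cont}
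\partial_t\rho_Q+\dv J=0 .
\end{equation}

To prove \eqref{cont}, let $u_j=\cU\Phi_\ini e_j\in C(I,H^1)\cap C^1(I,H^{-1})$. For real $\psi\in C_c^\infty$,
$$\frac d{dt}\langle u_j,\psi u_j\rangle=2\int\nabla\psi\cdot\im(\bar u_j\nabla u_j)-2\im\langle\psi u_j,X_\gamma u_j\rangle .$$
We may integrate in time and sum over $j$, since $\chi_z\Phi$, $\chi_z\nabla\Phi$ and, by \eqref{Hardy}, $\chi_zX_\gamma\Phi$ are Hilbert-Schmidt, locally uniformly in $t$. The sum
$$\sum_j\langle\psi u_j,X_\gamma u_j\rangle=\lambda\iint\psi(x)\frac{|\gamma(x,y)|^2}{|x-y|}\,dx\,dy$$
is real. Hence $\partial_t\rho_\gamma+\dv j_\Phi=0$, where $j_\Phi=2\im\langle\Phi(x),\nabla\Phi(x)\rangle$. The same computation for the stationary state gives $\dv j_{\Phi_*}=0$. Since $J=j_\Phi-j_{\Phi_*}$, we obtain \eqref{cont}. By \eqref{Sob} it may be tested against any $\psi\in H^3$, and in particular against $\psi\in\Pi L^2$.
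\end{proof}

We now come to the energy.

\begin{lemma}\label{energy}
The identity \eqref{bal} holds on the maximal interval of existence.
\end{lemma}

\begin{proof}
\emph{Step 1: phases in $L^2$.} For $Y\in\cY$, set $R=Y\Phi_*+\Phi_*Y^*+YY^*$ and
$$F(Y)=\tr(Y^*H_*Y)-\tr(YH_*Y^*)-\tfrac12\tr(RX_R).$$
This is a continuous polynomial on $\cY$. With respect to the pairing $2\re\tr(\delta Y^*\,\cdot\,)$, its gradient is $[H_*,Y]-X_R(\Phi_*+Y)$.

Let $\theta\in\Theta\cap L^2$. Then $Y_\theta:=\Phi_\theta-\Phi_*$ belongs to $\cY$ by \eqref{gB}. The corresponding $R$ is $\gamma_\theta-\gamma_*$, and the gradient of $F$ at $Y_\theta$ is $G_\theta$. By \eqref{G},
$$\frac d{ds}F(Y_{s\theta})=2\re\tr\big((-i\theta\Phi_{s\theta})^*G_{s\theta}\big)=-2s\int\theta\dv(\rho_*A)=2s\int\rho_*|A|^2 .$$
Hence $F(Y_\theta)=\int\rho_*|A|^2$. For $Y=Y_\theta+Z$ we have $R=(\gamma_\theta-\gamma_*)+Q$. Expanding $F$ around $Y_\theta$, we find
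\begin{equation}\label{FE}
F(Y_\theta+Z)+\frac1{8\pi\alpha}\int|\nabla V|^2=\cE .
\end{equation}

\emph{Step 2: an infrared regularization.} For $0<\varepsilon<1$, let $\Pi_\varepsilon=1(\varepsilon\le|p|\le1)$. We replace $\Pi$ by $\Pi_\varepsilon$ in the third equation of \eqref{sys}, and we take the initial values
$$\theta_\ini^\varepsilon=\Pi_\varepsilon\theta_\ini,\qquad Z_\ini^\varepsilon=e^{-i(\theta_\ini^\varepsilon-\theta_\ini)}Z_\ini,\qquad\varphi_\ini^\varepsilon=\Pi_\varepsilon\varphi_\ini .$$
The initial density is unchanged. Along the new solution $\theta(t)\in L^2$, and the proof of Lemma \ref{equiv} gives
$$V=4\pi\alpha(-\Delta)^{-1}1(|p|\ge\varepsilon)(\rho_\gamma-\rho_*-\nu)\in H^2 .$$
Thus $Y=\Phi-\Phi_*$ is continuous in $\cY$, and by \eqref{Phi} it solves
$$i\dot Y=[H_*,Y]+\cN(t,Y),\qquad\cN(t,Y)=(V-X_R)(\Phi_*+Y).$$
The map $\cN$ is continuous from $\R\times\cY$ into $\cY$. It is the gradient of the sum $\mathcal P(t,Y)$ of the exchange and electrostatic terms in \eqref{FE}.

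We argue as in \cite{Oz}. Let $\langle\cdot,\cdot\rangle$ denote the Hilbert-Schmidt product, extended to $\cY'\times\cY$. The operator $e^{itH_*}Ye^{-itH_*}$ is $C^1$ in $\cY$, and this conjugation leaves $\tr(Y^*H_*Y)-\tr(YH_*Y^*)$ invariant. The derivative of this difference is therefore $2\im\langle[H_*,Y],\cN\rangle$. On the other hand, $Y$ is continuous in $\cY$ and $C^1$ in $\cY'$, while $\cN$ is continuous into $\cY$. The mean value formula then gives
$$\frac d{dt}\mathcal P=2\re\langle\dot Y,\cN\rangle-\int V\dot\nu=-2\im\langle[H_*,Y],\cN\rangle-\int V\dot\nu .$$
Adding the two derivatives and using \eqref{FE}, we obtain \eqref{bal} for the regularized problem.

\emph{Step 3: the limit $\varepsilon\to0$.} The initial values converge in $\cY\times\Theta\times\Theta$. The right sides of the regularized systems are Lipschitz on bounded sets, uniformly in $\varepsilon$, and they converge pointwise. By Gronwall's lemma, the regularized solutions exist for small $\varepsilon$ on any compact subinterval of the maximal interval, and they converge there uniformly. The functional \eqref{E} is continuous on $\cY\times\Theta\times\Theta$, so \eqref{bal} passes to the limit.
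\end{proof}

The following lemma replaces the coercivity inequality of \cite{HLS}. We split $\mathcal M$ into a leading part and a lower-order part,
$$K=\|\nabla Z\|_2^2+\|\nabla V\|_{L^2}^2,\qquad L=\|ZH_*^{1/2}\|_2^2+\|A\|_{L^2}^2 .$$
Since $H_*\ge1$, we have $\|Z\|_2^2\le L$ and $\mathcal M\asymp K+L$.

\begin{lemma}\label{coer}
Along the solution,
\begin{equation}\label{KL}
cK-CL\le\cE\le C(K+L),\qquad\Big|\frac{dL}{dt}\Big|\le C(K+L).
\end{equation}
\end{lemma}

\begin{proof}
Pauli's principle gives $\|\Phi\|\le1$, and hence $\|Z\|\le2$. We use these bounds to reduce the cubic and quartic terms to quadratic ones.

First, $Q=Z\Phi^*+\Phi_\theta Z^*$ gives $\|Q\|_2\le2\|Z\|_2$ and
$$\nabla Q=(\nabla Z)\Phi^*+e^{-i\theta}(\nabla\Phi_*-iA\Phi_*)Z^* .$$
We estimate $\|A\Phi_*Z^*\|_2\le\|A\Phi_*\|_2\|Z\|$. By \eqref{Hardy} and \eqref{gB},
\begin{equation}\label{XQ}
\|X_Q\|_2\le C\|\nabla Q\|_2\le C(K+L)^{1/2}.
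\end{equation}
In particular $|\tr(QX_Q)|\le CL^{1/2}(K+L)^{1/2}$.

Second, let $s\in\{0,1\}$. In \eqref{G}, we estimate the terms linear in $A$ in the Hilbert-Schmidt norm, and the term $|A|^2$ in the trace norm. By \eqref{gB},
\begin{multline}\label{ZG}
\big|\langle ZH_*^{s/2},G_\theta H_*^{s/2}\rangle\big|\le\|ZH_*^{s/2}\|_2\,\big\|(2A\cdot\nabla+\dv A)\Phi_*H_*^{s/2}\big\|_2\\
+\|Z\|\,\big\||A|^2\Phi_*H_*^s\big\|_1\le CL .
\end{multline}

Since $\|X_{\gamma_\theta}\|=\|X_{\gamma_*}\|$, we have $-\frac12\Delta-C\le H_\theta\le-2\Delta+C$, uniformly in $\theta$. Also $\rho_*$ is bounded. Inserting these facts, \eqref{XQ} and \eqref{ZG} with $s=0$ into \eqref{E}, we obtain the two bounds on $\cE$.

It remains to estimate the derivative of $L$. The operator $\Xi=ZH_*^{1/2}$ is continuous in the Hilbert-Schmidt norm and solves
$$i\dot\Xi=[H_*,\Xi]+W\Xi+\Gamma H_*^{1/2}.$$
Since $W$ is bounded and self-adjoint,
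$$\frac d{dt}\|\Xi\|_2^2=2\im\langle\Xi,G_\theta H_*^{1/2}\rangle+2\im\langle\Xi,(V_h-X_Q)\Phi_\theta H_*^{1/2}\rangle .$$
The first term is at most $CL$ in absolute value, by \eqref{ZG} with $s=1$. For the second, \eqref{gB} and \eqref{XQ} give
$$\|(V_h-X_Q)\Phi_\theta H_*^{1/2}\|_2\le C\|V_h\|_{L^2}+C\|X_Q\|_2\le C(K+L)^{1/2}.$$
Here we used $\|V_h\|_{L^2}\le\|\nabla V\|_{L^2}$, which holds because the low frequencies have been absorbed into $\theta$. Finally,
$$\Big|\frac d{dt}\|A\|_{L^2}^2\Big|=2\Big|\int A\cdot\nabla\varphi\Big|\le K+L .\qedhere$$
\end{proof}

Theorem \ref{T1} follows from Lemmas \ref{local}, \ref{equiv}, \ref{energy} and the next statement.

\begin{corollary}\label{glob}
The maximal solution satisfies \eqref{exp} and is defined on all of $\R$.
\end{corollary}

\begin{proof}
By \eqref{KL}, there is a constant $C_0$ such that $\widetilde\cE:=\cE+C_0L$ is comparable to $K+L$, and hence to $\mathcal M$. By \eqref{bal} and \eqref{KL},
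$$\Big|\frac{d\widetilde\cE}{dt}\Big|\le\|\nabla V\|_{L^2}\|\dot\nu\|_\cC+C(K+L)\le C\widetilde\cE+\|\dot\nu\|_\cC^2 .$$
Gronwall's lemma gives \eqref{exp}. Since $\mathcal M$ controls the norm of $(Z,\theta,\varphi)$, Lemma \ref{local} shows that the solution is global.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Constants may now also depend on $m$, $M$ and $(R_j)$. We add $(\xi,\dot\xi)\in\ell^2\times\ell^2$ to the unknowns of \eqref{sys}, and we use
$$\nu=-\dv\int_0^1\sum_j\xi_j\,m(\cdot-R_j-s\xi_j)\,ds,\qquad\dot\nu=-\dv\sum_j\dot\xi_j\,m(\cdot-R_j-\xi_j).$$
If $\xi$ stays in a bounded set of $\ell^2$, the points $y_j=R_j+s\xi_j$ have a bounded number in each cube. For $g\in C_c^\infty$, the map $(a_j)\mapsto\sum_ja_jg(\cdot-y_j)$ is then bounded from $\ell^2$ to $L^2$. Consequently $\nu$ and $\dot\nu$, as elements of $\cC\cap L^2$, are Lipschitz on bounded sets. By duality, so is $(\nabla V_m(R_j+\xi_j))_j\in\ell^2$. All derivatives of $U_m$ are bounded and $\nabla U_m(R_j)=0$, so the same is true of $(\nabla U_m(R_j+\xi_j))_j$. Thus Lemma \ref{local} holds for the coupled system.

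Along a solution, $\nu$ is $C^1$ in $\cC$ and continuous in $L^2$. Lemmas \ref{equiv}, \ref{energy} and \ref{coer} therefore apply, and the constants in \eqref{KL} do not depend on $\nu$. We have $\int V\dot\nu=\sum_j\dot\xi_j\cdot\nabla V_m(R_j+\xi_j)$. Hence \eqref{bal} and \eqref{Newton} show that
$$\cE_{\rm tot}=\cE+\frac M2\|\dot\xi\|_{\ell^2}^2-\sum_j\big(U_m(R_j+\xi_j)-U_m(R_j)\big)$$
is conserved. By the equilibrium condition, the last sum is at most $C\|\xi\|_{\ell^2}^2$ in absolute value. For $C_0$ large, the quantity $\cE_{\rm tot}+C_0(L+\|\xi\|_{\ell^2}^2)$ is thus comparable to $\mathcal M+\|\xi\|_{\ell^2}^2+\|\dot\xi\|_{\ell^2}^2$. By \eqref{KL}, its derivative is bounded by a constant times itself. We conclude as in Corollary \ref{glob}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS} J. Avron, R. Seiler, and B. Simon, \emph{The index of a pair of projections}, J. Funct. Anal. \textbf{120} (1994), 220--237.
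\bibitem{BM} W. Borrelli and U. Morellini, \emph{Global well-posedness in a Hartree-Fock model for graphene}, J. Phys. A \textbf{58} (2025); arXiv:2411.14028.
\bibitem{BDF} A. Bove, G. Da Prato, and G. Fano, \emph{On the Hartree-Fock time-dependent problem}, Comm. Math. Phys. \textbf{49} (1976), 25--33.
\bibitem{CL} \'E. Canc\`es and C. Le Bris, \emph{On the time-dependent Hartree-Fock equations coupled with a classical nuclear dynamics}, Math. Models Methods Appl. Sci. \textbf{9} (1999), 963--990.
\bibitem{CS} \'E. Canc\`es and G. Stoltz, \emph{A mathematical formulation of the random phase approximation for crystals}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{29} (2012), 887--925.
\bibitem{CLL} I. Catto, C. Le Bris, and P.-L. Lions, \emph{On the thermodynamic limit for Hartree-Fock type models}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{18} (2001), 687--760.
\bibitem{Ch} J. M. Chadam, \emph{The time-dependent Hartree-Fock equations with Coulomb two-body interaction}, Comm. Math. Phys. \textbf{46} (1976), 99--104.
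\bibitem{CHP} T. Chen, Y. Hong, and N. Pavlovi\'c, \emph{Global well-posedness of the NLS system for infinitely many fermions}, Arch. Ration. Mech. Anal. \textbf{224} (2017), 91--123.
\bibitem{CDSM} C. Collot, E. Danesi, A.-S. de Suzzoni, and C. Mal\'ez\'e, \emph{Stability of homogeneous equilibria of the Hartree-Fock equation, for its equivalent formulation for random fields}, Probab. Math. Phys. \textbf{6} (2025); arXiv:2310.03442.
\bibitem{dS} A.-S. de Suzzoni, \emph{An equation on random variables and systems of fermions}, preprint (2015).
\bibitem{D} P. A. M. Dirac, \emph{Note on exchange phenomena in the Thomas atom}, Proc. Camb. Philos. Soc. \textbf{26} (1930), 376--385.
\bibitem{Ge} P. G\'erard, \emph{The Gross-Pitaevskii equation in the energy space}, Contemp. Math. \textbf{473} (2008), 129--148.
\bibitem{GL} M. Ghimenti and M. Lewin, \emph{Properties of periodic Hartree-Fock minimizers}, Calc. Var. Partial Differential Equations \textbf{35} (2009), 39--56.
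\bibitem{GHL} D. Gontier, C. Hainzl, and M. Lewin, \emph{Lower bound on the Hartree-Fock energy of the electron gas}, Phys. Rev. A \textbf{99} (2019), 052501.
\bibitem{HLS} C. Hainzl, M. Lewin, and C. Sparber, \emph{Existence of global-in-time solutions to a generalized Dirac-Fock type evolution equation}, Lett. Math. Phys. \textbf{72} (2005), 99--113.
\bibitem{KK} A. Komech and E. Kopylova, \emph{On the linear stability of crystals in the Schr\"odinger-Poisson model}, J. Stat. Phys. \textbf{165} (2016), 246--273.
\bibitem{LS} M. Lewin and J. Sabin, \emph{The Hartree equation for infinitely many particles. I. Well-posedness theory}, Comm. Math. Phys. \textbf{334} (2015), 117--170.
\bibitem{NY1} T. T. Nguyen and C. You, \emph{Plasmons for the Hartree equations with Coulomb interaction}, preprint (2023).
\bibitem{NY2} T. T. Nguyen and C. You, \emph{Asymptotic stability of Hartree-Fock homogenous equilibria in $\R^d$}, arXiv:2604.18952.
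\bibitem{Ov} A. W. Overhauser, \emph{Spin density waves in an electron gas}, Phys. Rev. \textbf{128} (1962), 1437--1452.
\bibitem{Oz} T. Ozawa, \emph{Remarks on proofs of conservation laws for nonlinear Schr\"odinger equations}, Calc. Var. Partial Differential Equations \textbf{25} (2006), 403--408.
\bibitem{Pa} A. Pazy, \emph{Semigroups of linear operators and applications to partial differential equations}, Springer, 1983.
\bibitem{RS} M. Reed and B. Simon, \emph{Methods of modern mathematical physics. IV. Analysis of operators}, Academic Press, 1978.

\end{thebibliography}

\end{document}
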